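# Rational injectivity of the Bost assembly map, and the Novikov conjecture for groups with rapid decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bost assembly map $K_*^G(\underline EG)\to K_*(\ell^1G)$ is rationally injective for every discrete group $G$. The same holds for every unconditional completion of $\mathbb CG$. Consequently every group with the rapid decay property satisfies the Novikov conjecture. This removes the cohomological hypothesis from the theorem of Connes and Moscovici.

## 1. Introduction

An elliptic operator invariant under a proper cocompact action of $G$ has a compactly supported index. Cyclic cocycles pair with this index and compute higher signatures [CM]. Homotopy invariance, however, is known only after passing to a completion of $\mathbb CG$. Carrillo Rouse [Ca] constructs compactly supported index maps for Lie groupoids and points to the remaining question: does completion lose the information that the cocycles detect?

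For $C_r^*G$ it can: the Baum–Connes assembly map is not always rationally injective [O1]. We show that for unconditional completions it never does.

An *unconditional completion* [La] is a Banach algebra completion $\mathcal A(G)$ of $\mathbb CG$ in which $|f|\le|f'|$ pointwise implies $\|f\|\le\|f'\|$. Examples are $\ell^1G$ and the completion for the norm $\|\,|f|\,\|_{C_r^*G}$.

**Theorem A.** *For every discrete group $G$ and every unconditional completion $\mathcal A(G)$, the assembly map*
$$\mu_{\mathcal A}:K_*^G(\underline EG)\otimes\mathbb Q\longrightarrow K_*(\mathcal A(G))\otimes\mathbb Q$$
*is injective. In particular, the Bost assembly map is rationally injective.*

Thus the higher index defined by any group cocycle, of any growth, factors through $K_*(\mathcal A(G))$.

A finitely generated group has *subexponential decay* if
$$\|f\|_{C_r^*G}\le e^{o(r)}\|f\|_2$$
for all $f$ supported in the word ball of radius $r$. Property RD (rapid decay) asks for a polynomial in place of $e^{o(r)}$.

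**Theorem B.** *Suppose that every finitely generated subgroup of $G$ has subexponential decay; for example, suppose that $G$ has property RD. Then the Baum–Connes assembly map $K_*^G(\underline EG)\to K_*(C_r^*G)$ is rationally injective. Hence the Novikov conjecture holds for $G$, and the higher $\widehat A$-genera defined by $H^*(G;\mathbb Q)$ vanish on closed spin manifolds of positive scalar curvature.*

### Previous results

Connes and Moscovici [CM] proved the Novikov conjecture for groups that have both property RD and polynomially bounded cohomology. Engel [En] proved the $\ell^1$ strong Novikov conjecture for polynomially contractible groups.

The full Bost conjecture is known for Lafforgue's class of groups, which contains the a-T-menable and the hyperbolic groups [La, MY]. It is also known for colimits of hyperbolic groups [BEL].

Rational injectivity for $\ell^1G$ follows from rational injectivity for a group $C^*$-algebra. This is known for groups acting properly on bolic spaces [KS] or admissible Hilbert–Hadamard spaces [GWY], and for groups that coarsely embed in Hilbert space [STY] or in a Banach space with property (H) [KY]. For arbitrary groups it is known on classes detected by the subring generated by cohomology of degree at most two [HS].

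Theorem A has no hypothesis on the group or the class. Theorem B has no geometric, finiteness or cohomological hypothesis. We do not prove surjectivity, integral injectivity, or the Novikov conjecture for all groups.

### Method and credit

Cyclic cochains on $\mathbb CG$ arise from circle-equivariant differential forms on a space of loops in $G$ (compare [Bu, Jo]). As in equivariant localization [BGV], we multiply a group cocycle by an equivariantly closed form that cuts it off to loops concentrated in a ball of radius $R$. We then truncate in degree $2m$. The result fails to be a cocycle only by a factor $\varepsilon^m$, where $\varepsilon\to0$ as $R\to\infty$.

The method behind the curvature estimates is due to OpenAI's proof of the $\ell^1$-Bass conjecture [O2]. That proof averages loops at several time scales, smooths the resulting measures, pairs them through odd time kernels, and bounds Pfaffians by singular values. It shows that certain traces vanish, in a situation where no loop is fixed by the circle action. Section 5 gives a self-contained variant of the construction; no result of [O2] is assumed.

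Here the fixed loops carry the group homology, and we must show that it survives. The additional ingredients are:

- the localized cochains of Section 6;
- Lemma 6.1, which replaces an arbitrary cocycle, at scale $R$, by one of at most doubly exponential size;
- the comparison with indices of propagation about $1/m$ in Section 3, which works in every unconditional completion.

## 2. Cochains and indices

We first make two standard reductions. Both sides of the assembly map commute with directed unions of subgroups, so we may assume that $G$ is finitely generated. Odd degree reduces to even degree by replacing $G$, $\mathcal A(G)$ and a class $z$ by $G\times\mathbb Z$, $\ell^1(\mathbb Z,\mathcal A(G))$ and $z\times[S^1]$.

Write $\ell(x,y)=|x^{-1}y|$ for the word metric and $\mathbb B(x,r)$ for its closed balls. Fix $\kappa$ with $|\mathbb B(x,r)|\le e^{\kappa r}$.

### 2.1 Cyclic cochains

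Fix $v\in G$ of finite order $q$, with centralizer $Z$. A reader interested only in the Novikov conjecture may take $v=1$.

Extend each tuple $\mathbf x=(x_0,\dots,x_n)\in G^{n+1}$ to a sequence indexed by $\mathbb Z$, using $x_{i+n+1}=vx_i$. Put
$$g_i=x_{i-1}^{-1}x_i,\qquad \ell_i=|g_i|,\qquad \ell(\mathbf x)=\sum_{i=0}^n\ell_i .$$
We call $\ell(\mathbf x)$ the *length* of $\mathbf x$. Its *diameter* is that of the finite set $\{x_i:i\in\mathbb Z\}$. The map $\mathbf x\mapsto(g_0,\dots,g_n)$ identifies $Z\backslash G^{n+1}$ with the set of tuples whose product is conjugate to $v$.

An *$n$-cochain* is a $Z$-invariant function $G^{n+1}\to\mathbb C$ that vanishes when $x_{i-1}=x_i$ for some $1\le i\le n$. Define
$$
\begin{aligned}
b\varphi(x_0,\dots,x_n)&=\sum_{i=0}^n(-1)^i\varphi(x_0,\dots,\widehat{x_i},\dots,x_n),\\
B\varphi(x_0,\dots,x_n)&=\sum_{i=0}^n(-1)^{ni}\varphi(x_{i-1},x_i,\dots,x_{i+n}).
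\end{aligned}\tag{2.1}
$$
Every tuple on the right has length at most $\ell(\mathbf x)$. This is the component at $v$ of the normalized $(b,B)$-complex of $\mathbb CG$.

A *group cocycle at $v$* is an alternating cochain $c$ with $bc=0$ that is unchanged when any one $x_i$ is replaced by $vx_i$. It satisfies $Bc=0$. These cocycles represent all of $H^*(Z;\mathbb C)$, since $Z$ acts on $\langle v\rangle\backslash G$ with finite stabilizers.

Let $\mathcal L^1$ be the trace class operators on a Hilbert space. Extend the trace to the unitization $(\mathcal L^1)^+$ by $\operatorname{Tr}1=0$, and then to matrices. An $n$-cochain defines a multilinear form on matrices over $(\mathcal L^1)^+[G]$:
$$\varphi^\sharp(f_0,\dots,f_n)=\sum_{\mathbf x\in Z\backslash G^{n+1}}\varphi(\mathbf x)\operatorname{Tr}\big(f_0(g_0)\cdots f_n(g_n)\big).$$
The operation $\sharp$ commutes with $b$ and $B$. For an even cochain $\varphi=(\varphi_0,\varphi_2,\dots,\varphi_{2m})$ and an idempotent $e$, put
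$$\langle\varphi,e\rangle=\sum_{k=0}^m(-1)^k\frac{(2k)!}{k!}\,\varphi^\sharp_{2k}(e-\tfrac12,e,\dots,e).$$

Let $\psi=(b+B)\varphi$. For a smooth path of idempotents, the transgression formula for the Chern character [GS] gives
$$\frac d{dt}\langle\varphi,e_t\rangle=\sum_{k=0}^m\frac{(2k)!}{k!}\sum_{i=1}^{2k+1}\pm\,\psi^\sharp_{2k+1}\big(e_t-\tfrac12,e_t,\dots,(2e_t-1)\dot e_t,\dots,e_t\big).\tag{2.2}$$
Here $(2e_t-1)\dot e_t$ occupies slot $i$, with slots numbered from $0$.

### 2.2 Index idempotents

Every $z\in K_0^G(\underline EG)$ is represented by a twisted Dirac operator $D$ on a proper cocompact $G$-manifold $V$ [BHS]. Let $H=H^+\oplus H^-$ be its Hilbert space and $U_g$ the action of $G$.

Choose a real $\xi\in C_c^\infty(V)$ with $\sum_g(g\xi)^2=1$. For a bounded invariant operator $T$ of finite propagation, put
$$\widehat T=\sum_g(\xi TU_g\xi)\,g .$$
The sum is finite, and $T\mapsto\widehat T$ is multiplicative.

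Choose an odd real function $\mathsf s$ with limits $\pm1$ whose derivative has a smooth Fourier transform supported in $[-1,1]$. Let $J_\pm:H^\pm\to H^\mp$ be the blocks of $\mathsf s(tD)$, and let $S_\pm=1-J_\mp J_\pm$ on $H^\pm$. The Connes–Moscovici idempotent is
$$e_*+\begin{pmatrix}S_+^2&S_+(1+S_+)J_-\\ S_-J_+&-S_-^2\end{pmatrix},\qquad e_*=\begin{pmatrix}0&0\\0&1\end{pmatrix}.$$
Apply $T\mapsto\widehat T$ to the four operator entries. This gives a smooth path of idempotents $e_t\in M_2(\mathcal L^1[G]^+)$, for $0<t\le1$.

The four entries are blocks of fixed Schwartz functions of $tD$, and they have propagation at most $5t$. Also, $\xi(1+D^2)^{-N}$ is trace class for large $N$. So the path has the following properties.

**(P)** All $e_t$ are supported in one finite subset of $G$. Their coefficients have uniformly bounded operator norms. The coefficients of $\dot e_t$ have trace norms $O(t^{-N})$ for some $N$.

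For $\lambda\ge0$, let $\mathfrak A_\lambda$ be the completion of $\mathcal L^1[G]$ for the algebra norm
$$\|f\|_{\rm tr}=\Big\|\sum_ge^{\lambda|g|}\|f(g)\|_1\,g\Big\|_{\mathcal A(G)}.$$
Define $\|f\|_{\rm op}$ in the same way, using operator norms. We use two known facts from index theory.

**(I1)** *Under $K_0(\mathfrak A_0)\cong K_0(\mathcal A(G))$, the class $[e_1]-[e_*]$ is $\mu_{\mathcal A}(z)$.*

This is the parametrix description of the index map of [La]. The isomorphism holds because $\bigcup_nM_n(\mathcal A(G))$ is dense in $\mathfrak A_0$.

**(I2)** *If $z$ has infinite order, then $\langle c,e_1\rangle\ne0$ for some $v$ of finite order and some group cocycle $c$ at $v$ of even degree.*

Indeed, by the higher index theorem, $\langle c,e_1\rangle$ is a nonzero constant times $\langle[c],\operatorname{ch}_vz\rangle$. Here $\operatorname{ch}_vz\in H_{\rm ev}(Z;\mathbb C)$ is the image of the Atiyah–Segal–Singer class of the fixed set $V^v$. For free actions this is [CM]; for proper actions see [Pe, CWW, PPST]. The Baum–Connes Chern character $\bigoplus_{[v]}\operatorname{ch}_v$ is an isomorphism after tensoring with $\mathbb C$ [BC, CWW].

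### 2.3 The main estimate

From now on $a$ is a large integer, and
$$R=a^{10},\qquad m=\lceil e^{aR}\rceil .$$
The letter $C$ denotes constants that may change from line to line and may depend on the fixed data. **They never depend on $a$, on a tuple, or on its number of entries.**

**Proposition 2.1.** *Fix a group cocycle $c$ at $v$ of even degree $n_0$, and fix $r_*,\lambda>0$. For all large $a$ there is an even cochain $\varphi=(\varphi_0,\dots,\varphi_{2m})$, with each $|\varphi_{2k}|$ bounded by a multiple of $e^{\lambda\ell(\mathbf x)}$, such that:*

1. *On tuples of diameter at most $r_*$, we have $\varphi_{n_0}=c$, and the other components vanish.*
2. *Both $\varphi$ and $\psi=(b+B)\varphi$ vanish on $\mathbf x$ unless $\ell(x_i,vx_i)\le2R$ for some $i$.*
3. *For $0\le k\le m$,*
$$|\psi_{2k+1}(\mathbf x)|\le\frac1{k!}\Big(\frac C{\sqrt a}\Big)^me^{\lambda\ell(\mathbf x)}.$$

We deduce the theorems first. The proposition is proved in Sections 4–6.

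## 3. Proofs of the theorems

**Lemma 3.1.** *Let $\psi$ be an $n$-cochain with $|\psi(\mathbf x)|\le Ae^{\lambda\ell(\mathbf x)}$ that satisfies the support condition in Proposition 2.1(2). If $f_j$ has no scalar part, then*
$$|\psi^\sharp(f_0,\dots,f_n)|\le A(n+1)e^{CR}\,\|f_j\|_{\rm tr}\prod_{i\ne j}\|f_i\|_{\rm op}.$$

*Proof.* Put $F_i(g)=e^{\lambda|g|}\|f_i(g)\|$, using the trace norm for $i=j$ and the operator norm otherwise. Read these indices modulo $n+1$. Since $g_{i+1}\cdots g_{i+n+1}=x_i^{-1}vx_i$, the support condition bounds the left side by
$$A\sum_{i=0}^n\ \sum_{|g|\le2R}(F_{i+1}*\dots*F_{i+n+1})(g).$$
Unconditionality gives $|F(g)|\,\|g\|_{\mathcal A}\le\|F\|_{\mathcal A}$. Submultiplicativity gives $\|g\|_{\mathcal A}\ge\|g^{-1}\|_{\mathcal A}^{-1}\ge e^{-C(1+|g|)}$. There are at most $e^{2\kappa R}$ elements $g$ in the sum. The bound follows. ∎

### Proof of Theorem A

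Suppose that $z\in K_0^G(\underline EG)$ has infinite order and that $\mu_{\mathcal A}(z)=0$. Choose $v$ and $c$ as in (I2).

The algebra $\mathfrak A_0$ is the Banach inductive limit of the $\mathfrak A_\lambda$ as $\lambda\downarrow0$. By (I1) and continuity of $K$-theory, $[e_1]=[e_*]$ over $\mathfrak A_\lambda^+$ for some $\lambda>0$. After adding a constant scalar idempotent, we can therefore continue the path $e_t$ piecewise smoothly over $1\le t\le2$, in matrices over $\mathfrak A_\lambda^+$, so that $e_2$ is scalar. This path is fixed independently of $a$.

Let $K=\operatorname{supp}\xi$ and put
$$r_*=1+q\max\{|g|:\operatorname{dist}_V(K,gK)\le15\}.$$
Take $\varphi$ from Proposition 2.1. By Lemma 3.1, $\varphi^\sharp$ and $\psi^\sharp$ extend continuously to $\mathfrak A_\lambda^+$.

*The value at $t=1/m$.* A term of $\langle\varphi,e_{1/m}\rangle$ is a product of at most $2m+1$ operators of propagation at most $5/m$. After moving the unitaries $U_{g_i}$ to the right, these operators are separated by cutoffs supported in the sets $x_{-1}^{-1}x_iK$.

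The term therefore vanishes unless $x_{-1}K,\dots,x_nK$ are pairwise within distance $15$. Consecutive $v$-translates of $\{x_{-1},\dots,x_n\}$ overlap, so such a tuple has diameter at most $r_*$. Hence
$$\langle\varphi,e_{1/m}\rangle=\langle c,e_{1/m}\rangle=\langle c,e_1\rangle .$$
The last equality is (2.2) for the cocycle $c$.

*The variation.* On $[1/m,2]$, property (P) and compactness of $[1,2]$ give $\|e_t\|_{\rm op}\le C$. In (2.2) we may remove the scalar part of $(2e_t-1)\dot e_t$, because $\psi$ is normalized. What remains has norm $\|\cdot\|_{\rm tr}$ at most $Cm^N$.

Now apply Lemma 3.1, Proposition 2.1(3) and $(2k)!/k!\le4^kk!$. Since $e^{CR}\le m$ for large $a$, we get
$$\Big|\frac d{dt}\langle\varphi,e_t\rangle\Big|\le\sum_{k=0}^m(2k+2)^2\,4^k\,C^{2k+2}\,m^Ne^{CR}\Big(\frac C{\sqrt a}\Big)^m\le\Big(\frac C{\sqrt a}\Big)^m .$$

Finally, $\langle\varphi,e_2\rangle=0$ because $e_2$ is scalar. So $|\langle c,e_1\rangle|\le2(C/\sqrt a)^m$ for all large $a$. Letting $a\to\infty$ contradicts (I2). ∎

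### Proof of Theorem B

We may assume that $G$ is finitely generated. Let $\mathcal A(G)$ be the completion for $\|\,|f|\,\|_{C_r^*G}$. For $f$ supported in the ball of radius $r$,
$$\|f\|_{C_r^*G}\le\|f\|_{\mathcal A}\le e^{o(r)}\|f\|_2\le e^{o(r)}\|f\|_{C_r^*G}.$$
Apply this to the entries of the powers of $f\in M_n(\mathbb CG)$. It shows that $f$ has the same spectral radius in the two completions.

Suppose that such an $f$ is invertible over $C_r^*G$. Choose $f'\in M_n(\mathbb CG)$ with $1-ff'$ and $1-f'f$ of $C^*$-norm less than $1$. Their spectral radii over $\mathcal A(G)$ are less than $1$, so $f$ is invertible over $\mathcal A(G)$.

Thus the open sets $GL_n(\mathcal A(G))$ and $GL_n(C_r^*G)$ have the same intersection with the dense subspace $M_n(\mathbb CG)$. Piecewise linear approximation of spheres and discs shows that the inclusion is a weak equivalence. Hence $K_*(\mathcal A(G))\cong K_*(C_r^*G)$; compare [La, Ni].

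The Baum–Connes map is $\mu_{\mathcal A}$ followed by this isomorphism, so it is rationally injective by Theorem A. The consequences for higher signatures and scalar curvature are the theorems of Mishchenko–Kasparov [Ka] and Rosenberg [Ro]. ∎

## 4. Forms on loops

Let
$$\Sigma_n=\{s\in\mathbb R^{n+1}:s_0\le s_1\le\dots\le s_n\le s_0+1\},$$
and set $s_{i+n+1}=s_i+1$. A tuple $\mathbf x$ and a point $s\in\Sigma_n$ define a *loop*: the step function $\gamma:\mathbb R\to G$ equal to $x_i$ on $[s_i,s_{i+1})$. It satisfies $\gamma(t+1)=v\gamma(t)$. Write
$$\partial_i=\partial/\partial s_i,\qquad X=-\sum_{i=0}^n\partial_i .$$
The flow of $X$ replaces $\gamma(t)$ by $\gamma(t+\epsilon)$.

Three changes of coordinates leave the loop unchanged:

- renumbering all pairs $(x_i,s_i)$ by a shift of the index;
- deleting $(x_i,s_i)$ on the face $s_i=s_{i+1}$;
- forgetting $(x_i,s_i)$ when $x_{i-1}=x_i$.

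A *loop form* is a family of smooth forms $\omega_{\mathbf x}$ on the $\Sigma_n$ that is compatible, under pullback, with these changes. We also require invariance under $Z$ and under the flow of $X$. Loop forms are closed under $\wedge$, $d$ and contraction $\iota_X$.

All our forms will be built from functions of the loop $\gamma$ and their differentials. For these, compatibility is automatic.

Using the component of degree $n$, define
$$I\omega(x_0,\dots,x_n)=(-1)^n\int_{0=s_0\le s_1\le\dots\le s_n\le1}\omega_{\mathbf x}(\partial_1,\dots,\partial_n)\,ds_1\cdots ds_n .$$

**Lemma 4.1.** *The functions $I\omega$ are cochains, and $(b+B)I=I(d+\iota_X)$.*

*Proof.* If $x_{i-1}=x_i$, then $\iota_{\partial_i}\omega_{\mathbf x}=0$. This gives the normalization.

The numbers $t_i=s_{i+1}-s_i$ are barycentric coordinates on the domain of integration, and $dt_1\cdots dt_n=(-1)^nds_1\cdots ds_n$. So $I$ is integration over the standard oriented simplex. Stokes' theorem gives $bI=Id$.

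Consider the $i$th term of $BI\omega(\mathbf x)$ in (2.1). Its zeroth jump is trivial, since $v^{-1}x_{i+n}=x_{i-1}$. Forget this jump and renumber; the renumbering has sign $(-1)^{ni}$. The term becomes $(-1)^{n+1}$ times the integral of $\omega_{\mathbf x}(\partial_0,\dots,\partial_n)$ over $\{s\in\Sigma_n:s_{i-1}\le0\le s_i\}$.

For $0\le i\le n$ these regions tile $\{0\le s_n\le1\}$, a fundamental domain for translation by $1$. By translation invariance the sum is
$$(-1)^n\int_{s_0=0}\omega_{\mathbf x}(X,\partial_1,\dots,\partial_n)=I\iota_X\omega(\mathbf x).\qquad∎$$

## 5. Six one-forms

We construct loop one-forms $\alpha_0,\dots,\alpha_5$ with two properties. Their curvatures have small Pfaffians (Lemma 5.2). The functions $\alpha_j(X)$ cannot all be small on a spread-out loop of length at most $am$ (Lemma 5.3).

### 5.1 Smoothing in the group

Put $h=2\kappa+2$. For a probability measure $\nu$ on $G$ with finite first moment, define a probability measure $\Psi(\nu)$ by
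$$\Psi(\nu)_y\ \propto\ \exp\Big(-h\sum_x\nu_x\,\ell(x,y)\Big).$$
The map $\Psi$ is equivariant, and $\Psi(\nu)$ has exponential tails. Also put
$$\sigma_r(\nu)=(\nu\otimes\nu)\{(x,y):\ell(x,y)>r\}.$$
By averaging, some $x$ in the support of $\nu$ satisfies $\nu(\mathbb B(x,r))\ge1-\sigma_r(\nu)$.

**Lemma 5.1.** *Suppose that $r\ge1$ and $\nu(\mathbb B(x,r))\ge3/4$. Then both $P=\Psi(\nu)$ and $P=\Psi(\Psi(\nu))$ satisfy $\sum_yP_y\,\ell(x,y)^2\le Cr^2$.*

*Proof.* Let $n=\ell(x,y)$. The function $\ell(\cdot,y)-\ell(\cdot,x)$ is at least $n-2r$ on $\mathbb B(x,r)$ and at least $-n$ everywhere. Its $\nu$-average is therefore at least $n/2-2r$. Thus
$$\Psi(\nu)_y\le\Psi(\nu)_y/\Psi(\nu)_x\le e^{2hr-(\kappa+1)n}.$$
The sphere of radius $n$ about $x$ has mass at most $e^{2hr-n}$, which proves the first bound. Chebyshev's inequality now gives $\Psi(\nu)(\mathbb B(x,Cr))\ge3/4$. Apply the first bound again. ∎

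### 5.2 Smoothing in time

Use the scales
$$w_j=a^{2^j+1},\quad\tau_j=w_j/m\quad(0\le j\le5),\qquad r_j=a^{4+j}\quad(0\le j\le6).$$
Then $r_6=R$, all $\tau_j$ tend to $0$, and
$$\sqrt{w_{j+1}}=a^{-1/2}w_j,\qquad r_5^2\log m\le Ca^{29}\le Ca^{-1/2}w_5.\tag{5.1}$$

Regard loops as functions on $\mathbb T=\mathbb R/q\mathbb Z$. Fix an even smooth probability density $\eta$ supported in $[-1,1]$. Define densities on $\mathbb T$ by
$$\eta_j(t)=\tau_j^{-1}\eta(t/\tau_j)\quad(j\le5),\qquad\eta_6=1/q,\qquad\rho_j=\eta_0*\dots*\eta_j .$$
Set
$$\nu_j(t)=\int_{\mathbb T}\rho_j(t-u)\,\delta_{\gamma(u)}\,du,\qquad p_j(t)=\Psi(\nu_j(t)).$$
The last measure $\nu_6$ is the *occupation measure* of the loop. It is independent of $t$ and invariant under $v$.

Differentiating gives
$$\partial_i\nu_j(t)=\sum_{l=0}^{q-1}\rho_j(t-s_i-l)\,(\delta_{v^lx_{i-1}}-\delta_{v^lx_i}).$$
Put $L_{ij}(t)=\ell_i\sum_l\rho_j(t-s_i-l)$. Since $\ell(\cdot,y)$ is 1-Lipschitz,
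$$\|\partial_i\nu_j(t)\|_1\le2L_{ij}(t),\qquad|\partial_i\log p_j(t)_y|\le2hL_{ij}(t).\tag{5.2}$$
For $j\le5$, Young's inequality gives
$$\|L_{ij}\|_{L^1(\mathbb T)}=q\ell_i,\qquad\|L_{ij}\|_{L^2(\mathbb T)}\le C\ell_i\tau_j^{-1/2}.\tag{5.3}$$

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1/10]$ and to $0$ on $[1/5,\infty)$. Define vectors $f_j(t)$ and symmetric bilinear forms as follows.

- For $j\le4$, let $f_j(t)=p_j(t)\in\ell^1(G)$ and
$$\langle f,f'\rangle_j=\sum_{\ell(y,y')>r_{j+1}/2}f_yf'_{y'} .$$
- For $j=5$, let $\beta(t)=\chi(\sigma_{r_5}(\nu_5(t)))$ and
$$f_5(t)=\beta(t)\sqrt{\Psi(p_5(t))}\in\ell^2(G).$$
The form $\langle\,,\rangle_5$ is the inner product.

The vectors and the bilinear forms have norm at most $1$.

The $f_j$ are smooth in $(s,t)$. Indeed, for a fixed tuple and $P=p_j$ or $P=\Psi(p_5)$, the function $\log P_y+h\ell(x_0,y)$ and each of its derivatives are bounded uniformly in $y$. Moreover $Xf_j=\partial_tf_j$.

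Let $\Lambda_j$ be the odd function on $\mathbb T$ with distributional derivative
$$\Lambda_j'=\delta_0-\eta_{j+1}*\eta_{j+1}.$$
Then $|\Lambda_j|\le1/2$. For $j\le4$ it is supported in $[-2\tau_{j+1},2\tau_{j+1}]$. Convolution with $\Lambda_5$ kills constants and multiplies the $n$th Fourier mode by a number of modulus at most $q/|n|$.

Define loop one-forms
$$\alpha_j=\iint_{\mathbb T^2}\Lambda_j(t-u)\,\langle f_j(u),df_j(t)\rangle_j\,dt\,du ,$$
where $d$ acts on $s$. Put $M_j=\alpha_j(X)$. Integration by parts gives
$$M_j=\iint(\eta_{j+1}*\eta_{j+1})(t-u)\langle f_j(u),f_j(t)\rangle_j\,dt\,du-\int\langle f_j(t),f_j(t)\rangle_j\,dt.\tag{5.4}$$
In particular $|M_j|\le q$. Since $\Lambda_j$ is odd,
$$d\alpha_j(\partial_i,\partial_{i'})=2\iint\Lambda_j(t-u)\langle\partial_if_j(u),\partial_{i'}f_j(t)\rangle_j\,dt\,du.\tag{5.5}$$

### 5.3 Curvature

**Lemma 5.2.** *For every loop, $0\le j\le5$ and $0\le k\le m$,*
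$$\Big|\frac{(d\alpha_j)^k}{k!}(\partial_{i_1},\dots,\partial_{i_{2k}})\Big|\le e^m\Big(\frac C{\sqrt a}\Big)^k\ell_{i_1}\cdots\ell_{i_{2k}}.$$
*Also $|\alpha_j(\partial_i)|+|\partial_iM_j|\le CR\,\ell_i$.*

*Proof.* Fix the tuple and the point $s$. We shall find a real Hilbert space $\mathcal H$, vectors $u_i\in\mathcal H$ and an operator $A$ such that
$$d\alpha_j(\partial_i,\partial_{i'})=\langle Au_i,u_{i'}\rangle,\qquad\|u_i\|\le C\ell_i\tau_j^{-1/2},\qquad\|\Pi A\Pi\|_1\le Ca^{-1/2}w_j\tag{5.6}$$
for every orthogonal projection $\Pi$ of rank at most $2m$.

This suffices. The quantity to be bounded is the absolute Pfaffian of the matrix $(\langle Au_i,u_{i'}\rangle)$ on the chosen indices. It is zero if the chosen vectors are dependent. Otherwise let $\Pi$ project onto their span. For $k\ge1$, Hadamard's inequality and the arithmetic–geometric mean inequality for singular values bound it by
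$$\prod_l\|u_{i_l}\|\cdot\big|\det(\Pi A|_{\Pi\mathcal H})\big|^{1/2}
\le\prod_l\|u_{i_l}\|\Big(\frac{\|\Pi A\Pi\|_1}{2k}\Big)^k
\le\Big(\frac C{\sqrt a}\Big)^k\Big(\frac mk\Big)^k\prod_l\ell_{i_l}.$$
Finally, $(m/k)^k\le e^m$.

*Proof of (5.6) for $j\le4$.* Take $\mathcal H=L^2(\mathbb T\times G,\ p_j(t)_y\,dt)$ and $u_i=\partial_i\log p_j$. The bound on $\|u_i\|$ follows from (5.2) and (5.3). By (5.5), we can take for $A$ the integral operator with kernel
$$2\Lambda_j(t-u)\,\mathbf 1\{\ell(y,y')>r_{j+1}/2\}.$$
This kernel is bounded by $1$ and supported where $|t-u|\le2\tau_{j+1}$. Each $p_j(t)$ has mass $1$, so $\|A\|_{\rm HS}^2\le4q\tau_{j+1}$. Therefore
$$\|\Pi A\Pi\|_1\le\sqrt{2m}\,\|A\|_{\rm HS}\le C\sqrt{w_{j+1}},$$
and (5.1) applies.

*Proof of (5.6) for $j=5$.* Let $\mathcal H_t=\mathbb R\oplus L^2(G,p_5(t))$ and $\mathcal H=\int^\oplus_{\mathbb T}\mathcal H_t\,dt$. Take
$$u_i(t)=(\partial_i\beta(t),\ \partial_i\log p_5(t)).$$
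By (5.2), $\|u_i(t)\|\le CL_{i5}(t)$, which gives the bound on $\|u_i\|$. We claim that there are operators $T_t:\mathcal H_t\to\ell^2(G)$ with
$$\partial_if_5(t)=T_tu_i(t),\qquad\|T_t\|_{\rm HS}\le Cr_5.\tag{5.7}$$

If $\sigma_{r_5}(\nu_5(t))\ge1/5$, then $\beta$ and $d\beta$ vanish, and we take $T_t=0$.

Otherwise choose $x$, measurably in $t$, with $\nu_5(t)(\mathbb B(x,r_5))\ge4/5$. Write $p=p_5(t)$ and $P=\Psi(p)$. Put
$$\Delta(y,y')=\ell(y,y')-\ell(x,y'),\qquad\widetilde\Delta(y,y')=\Delta(y,y')-\sum_{y''}P_{y''}\Delta(y,y'').$$
Then $|\widetilde\Delta(y,y')|\le2\ell(x,y)$. Since $\sum_y\partial_ip_y=0$,
$$\partial_i\log P_{y'}=-h\sum_y\widetilde\Delta(y,y')\,\partial_ip_y .$$
So the first part of (5.7) holds with
$$T_t(u^0,u)_{y'}=\sqrt{P_{y'}}\Big(u^0-\frac{h\beta}2\sum_y\widetilde\Delta(y,y')\,u_y\,p_y\Big).$$
By Lemma 5.1,
$$\|T_t\|_{\rm HS}^2\le1+h^2\sum_yp_y\,\ell(x,y)^2\le Cr_5^2 .$$
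This proves (5.7).

Let $T:\mathcal H\to L^2(\mathbb T;\ell^2G)$ act by the $T_t$. By (5.5), we can take $A=2T^*(\Lambda_5*)T$. Complexify, and let $E_n$ project onto the $n$th Fourier mode. Then
$$\|T\|\le Cr_5,\qquad\|E_nT\|_{\rm HS}^2=\frac1q\int_{\mathbb T}\|T_t\|_{\rm HS}^2\,dt\le Cr_5^2 .$$
The modes $0<|n|\le m$ contribute to $A$ an operator of trace norm at most $Cr_5^2\log m$. The remaining modes contribute an operator of norm at most $Cr_5^2/m$. Hence $\|\Pi A\Pi\|_1\le Cr_5^2\log m$, and (5.1) applies.

For the last assertion, (5.2) and (5.7) give $\|\partial_if_j(t)\|\le CR\,L_{ij}(t)$. Insert this in the definition of $\alpha_j$ and in the derivative of (5.4), and use (5.3). ∎

### 5.4 Spread-out loops are detected

Put $\sigma=\sigma_R(\nu_6)$.

**Lemma 5.3.** *There is $\varepsilon>0$ such that, for all large $a$, every loop with $\ell(\mathbf x)\le am$ and $\sigma\ge1/10$ satisfies $\sigma\sum_jM_j^2\ge\varepsilon$.*

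*Proof.* Otherwise there are loops, along a sequence $a\to\infty$, with length at most $am$, with $\sigma\ge1/10$, and with every $M_j\to0$. Let $t$ be uniformly distributed on $\mathbb T$, and put
$$S_j=\mathbb E\,\sigma_{r_j}(\nu_j(t)).$$
We show by induction that $S_j\to0$ for $0\le j\le6$. This is a contradiction, since $S_6=\sigma$.

The total length of the jumps of $\gamma$ in $[t-\tau_0,t+\tau_0]$ has expectation $2\tau_0\ell(\mathbf x)\le2a^3$. This total bounds the diameter of the support of $\nu_0(t)$. Since $r_0=a^4$, Markov's inequality gives $S_0\le2/a$.

Suppose that $S_j\to0$, where $j\le5$. Let $t'-t$ be independent of $t$, with density $\eta_{j+1}*\eta_{j+1}$. Then $t'$ is also uniform. Given $t$ and $t'$, draw independent samples $U$ from $\nu_j(t)$ and $U'$ from $\nu_j(t')$.

The pair $(U,U')$ has the law of $(\gamma(u),\gamma(u'))$, where $u$ is uniform and $u'-u$ is independent of $u$ with density $\rho_{j+1}*\rho_{j+1}$. Two independent samples from $\nu_{j+1}(t)$ have the same joint law. Therefore
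$$S_{j+1}=\mathbb P\{\ell(U,U')>r_{j+1}\}.$$

Put $P_t=p_j(t)$ if $j\le4$, and $P_t=\Psi(p_5(t))$ if $j=5$. Choose $x(t)$ so that $\mathbb B(x(t),r_j)$ has $\nu_j(t)$-mass at least $1-\sigma_{r_j}(\nu_j(t))$. We have $S_j\to0$ and $r_{j+1}=ar_j$. So Lemma 5.1 and Chebyshev's inequality give the following.

$(*)$ With probability $1-o(1)$, a sample from $\nu_j(t)$ or from $P_t$ lies within $r_{j+1}/8$ of $x(t)$. The same holds at $t'$.

By the triangle inequality, it now suffices to find samples $Y$ from $P_t$ and $Y'$ from $P_{t'}$ such that $\ell(Y,Y')\le r_{j+1}/2$ with probability $1-o(1)$.

Let $j\le4$. By $(*)$, the second integral in (5.4) tends to $0$. Since $M_j\to0$, so does the first. That integral equals $q\,\mathbb P\{\ell(Y,Y')>r_{j+1}/2\}$ for conditionally independent samples $Y,Y'$.

Let $j=5$. The second integral in (5.4) is $\int\beta^2=q-o(1)$. Since $M_5\to0$, we get $\mathbb E\langle f_5(t),f_5(t')\rangle\to1$. Hence $\mathbb E\langle\sqrt{P_t},\sqrt{P_{t'}}\rangle\to1$, and
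$$\mathbb E\|P_t-P_{t'}\|_1\le2\,\mathbb E\big\|\sqrt{P_t}-\sqrt{P_{t'}}\big\|_2\to0 .$$
We can therefore couple the samples so that $Y=Y'$ with probability $1-o(1)$. This completes the induction. ∎

## 6. Proof of Proposition 2.1

### 6.1 Controlling the size of the cocycle

The cocycle $c$ may grow arbitrarily fast. At any one scale, it can be replaced by a cocycle of controlled size.

**Lemma 6.1.** *For large $a$ there is a $Z$-invariant function $c'$ on the $(n_0+1)$-tuples of diameter at most $2R$ such that:*

- *$bc'=0$ on tuples of diameter at most $2R$;*
- *$c'=c$ on tuples of diameter at most $r_*$;*
- *$|c'|\le e^m$.*

*Proof.* The $Z$-orbit of a tuple is determined by its increments $g_i$. So the first two conditions form a linear system in $N\le e^{CR}$ unknowns. Its matrix has integer entries, and each row has $\ell^1$-norm at most $n_0+2$. Its right side is bounded independently of $a$. The system is solvable, since $c$ solves it.

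Choose a nonsingular square submatrix of maximal size. Set the unknowns outside its columns to zero, and solve the chosen equations. They span the row space, so this solves the whole system.

The determinant of the submatrix is a nonzero integer. Cramer's rule and Hadamard's inequality give
$$|c'|\le CN(n_0+2)^N\le\exp(e^{CR}).$$
Since $m\ge e^{aR}$, this is at most $e^m$ for large $a$. ∎

### 6.2 A closed form on concentrated loops

Write $\nu=\nu_6$. Fix a smooth $\zeta:[0,1]\to[0,1]$ equal to $0$ on $[0,1/2]$ and to $1$ on $[3/5,1]$. On the region $\sigma<1/4$, define a probability measure by
$$\pi_y=\frac{\nu_y\,\zeta(\nu(\mathbb B(y,R)))}{\sum_{y'}\nu_{y'}\,\zeta(\nu(\mathbb B(y',R)))}.$$
By Markov's inequality the denominator is at least $1-\frac52\sigma\ge\frac38$. From (5.2) and $L_{i6}=\ell_i$, we get
$$\|\partial_i\pi\|_1+|\partial_i\sigma|\le C\ell_i.\tag{6.1}$$

At each point $s$, both $\pi_y$ and $d\pi_y$ vanish for $y$ outside
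$$\mathcal Y=\{y:\nu(\mathbb B(y,R))>1/2\}.$$
This set is $v$-invariant. It has diameter at most $2R$, since two sets of mass greater than $1/2$ intersect. So the finite sum
$$W=\sum c'(y_0,\dots,y_{n_0})\,\pi_{y_0}\,d\pi_{y_1}\wedge\dots\wedge d\pi_{y_{n_0}}$$
is a well-defined smooth form on this region.

Since $X\pi=0$, we have $\iota_XW=0$. Since $\sum\pi_y=1$ and $\sum d\pi_y=0$, we also have
$$dW=\sum_{y_0,\dots,y_{n_0+1}\in\mathcal Y}bc'(y_0,\dots,y_{n_0+1})\,\pi_{y_0}\,d\pi_{y_1}\wedge\dots\wedge d\pi_{y_{n_0+1}}=0 .$$

### 6.3 The localized cochain

Put
$$\alpha=\sigma\sum_{j=0}^5M_j\alpha_j,\qquad Q=\alpha(X)=\sigma\sum_{j=0}^5M_j^2 .$$
Let $\varepsilon$ be as in Lemma 5.3. Choose a smooth function $F$ with
$$F=1\text{ near }0,\qquad F=0\text{ on }[\varepsilon,\infty),\qquad|F^{(k)}|\le(Cm)^k\quad(0\le k\le m).$$
For example, convolve the indicator of $[-\varepsilon/2,\varepsilon/2]$ with $m$ copies of $\eta$, each rescaled to a probability density supported in $[-\varepsilon/(4m),\varepsilon/(4m)]$. To bound $F^{(k)}$, put each derivative on a different copy.

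Define
$$\theta=\sum_{k\ge0}F^{(k)}(Q)\frac{(d\alpha)^k}{k!},\qquad\Omega=\chi(\sigma)\,W\wedge\theta .$$
The sum is finite on each $\Sigma_n$. The form $\Omega$ is extended by zero where $\sigma\ge1/4$.

Invariance of $\alpha$ gives $\iota_Xd\alpha=-dQ$, so $(d+\iota_X)\theta=0$. Therefore
$$(d+\iota_X)\Omega=\chi'(\sigma)\,d\sigma\wedge W\wedge\theta .$$
If $\ell(\mathbf x)\le am$ and $\chi'(\sigma)\ne0$, then Lemma 5.3 gives $Q\ge\varepsilon$, and so $\theta=0$. Thus
$$(d+\iota_X)\Omega_{\mathbf x}=0\qquad\text{whenever }\ell(\mathbf x)\le am.\tag{6.2}$$

Let $\varphi$ consist of the components of $I\Omega$ of degree at most $2m$. We verify the three properties.

**Property 1.** Suppose that $\mathbf x$ has diameter at most $r_*\le R$. Then $\sigma=0$ on all of $\Sigma_n$. Hence $\alpha=0$, $\theta=1$ and
$$\pi=\nu=\sum_{i=0}^nt_i\,\frac1q\sum_{l=0}^{q-1}\delta_{v^lx_i}.$$
On the tuples that occur we have $c'=c$, and $c$ is $v$-invariant in each variable. So
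$$\Omega_{\mathbf x}=\sum c(x_{i_0},\dots,x_{i_{n_0}})\,t_{i_0}\,dt_{i_1}\wedge\dots\wedge dt_{i_{n_0}} .$$
This form has degree $n_0$. For $n=n_0$, alternation shows that it equals $n_0!\,c(\mathbf x)\,dt_1\wedge\dots\wedge dt_{n_0}$. Its integral is $c(\mathbf x)$.

**Property 2.** If $\Omega_{\mathbf x}\ne0$, then at some $s$ the measure $\pi$ is defined and charges some $x_i$. Both $x_i$ and $vx_i$ lie in $\mathcal Y$, so $\ell(x_i,vx_i)\le2R$. By (2.1), this support condition passes from $\varphi$ to $\psi$.

**Property 3.** We first bound $\varphi_{2k}$, for $n_0/2\le k\le m$; the lower components vanish. Put $l=k-n_0/2$. The form $(d\alpha)^l/l!$ is the part of degree $2l$ of
$$\prod_{j=0}^5\exp(\sigma M_j\,d\alpha_j)\ \wedge\ \prod_{j=0}^5\big(1+d(\sigma M_j)\wedge\alpha_j\big).$$
Together with $W$, this gives thirteen factors. Their product, evaluated on $(\partial_1,\dots,\partial_{2k})$, is a signed sum over at most $13^{2k}$ ways to distribute the vectors among the factors.

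In each nonzero term, $W$ takes $n_0$ vectors and the last six factors take at most twelve. So the six exponentials take at least $2(l-6)$ vectors. By Lemmas 5.2 and 6.1 and by (6.1), each term is at most
$$C^m\,R^{12}\,a^{-(l-6)/2}\prod_{i=1}^{2k}\ell_i .$$
Any fixed power of $a$ is at most $e^m$ for large $a$. Including the factor $F^{(l)}(Q)$, we obtain
$$|\Omega_{\mathbf x}(\partial_1,\dots,\partial_{2k})|\le C^m\,m^k\,a^{-k/2}\prod_{i=1}^{2k}\ell_i .$$

The simplex has volume $1/(2k)!\le1/(k!)^2$. Also $m^k/k!\le e^m$ and $\ell_i\le Ce^{\lambda\ell_i/2}$. Hence
$$|\varphi_{2k}(\mathbf x)|\le\frac{C^ma^{-k/2}}{k!}\,e^{\lambda\ell(\mathbf x)/2}\qquad(0\le k\le m).\tag{6.3}$$
This includes the growth bound on $\varphi$ asserted in the proposition.

In top degree, $\psi_{2m+1}=b\varphi_{2m}$. The required estimate follows from (2.1) and (6.3) with $k=m$.

For $k<m$, Lemma 4.1 and (6.2) show that $\psi_{2k+1}(\mathbf x)=0$ when $\ell(\mathbf x)\le am$. When $\ell(\mathbf x)>am$, equations (2.1) and (6.3) give
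$$|\psi_{2k+1}(\mathbf x)|\le\frac{C^m}{k!}\,e^{\lambda\ell(\mathbf x)/2}\le\frac{(Ce^{-\lambda a/2})^m}{k!}\,e^{\lambda\ell(\mathbf x)}.$$
For large $a$ we have $e^{-\lambda a/2}\le a^{-1/2}$. This proves Proposition 2.1 and completes the proofs of Theorems A and B. ∎
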